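\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{A}{Theorem A}
\newtheorem*{B}{Theorem B}
\newtheorem*{C}{Theorem C}
\newtheorem*{Aone}{Theorem A.1}
\newtheorem*{Atwo}{Theorem A.2}
\newtheorem*{Athree}{Theorem A.3}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Wandering Continua and Denjoy's Theorem]
{Wandering Continua and Denjoy's Theorem for Holomorphic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the no wandering interval theorem from the real line to a class of plane sets which includes all quasicircles, quasi-trees, Ahlfors regular curves and boundaries of John domains. If a holomorphic map preserves such a set, then every wandering continuum in it converges to an attracting or parabolic cycle, whatever the critical orbits do. We also prove Denjoy's theorem for holomorphic homeomorphisms of Jordan curves under an accessibility condition at the critical values alone. For bounded type rotation numbers this condition, imposed on both sides of the curve, characterizes the invariant quasicircles.
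\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\mathbb C$ be a compact set and let $f$ be holomorphic in a neighborhood of $X$, with $f(X)\subset X$. We always assume that $f$ is nowhere locally constant. A \emph{continuum} is a compact connected set with more than one point. We call a continuum $K\subset X$ \emph{wandering} if
$$
f^{m}(K)\cap f^{n}(K)=\emptyset \quad\hbox{for all } 0\le m<n .
$$
When $X$ is an interval or a round circle, a wandering continuum must converge to a cycle. For circle diffeomorphisms this is Denjoy's theorem \cite{De}, and for analytic circle homeomorphisms with critical points it is due to Yoccoz \cite{Yo}. For maps with turning points it was obtained in steps by Guckenheimer, de Melo and van Strien, Blokh and Lyubich, and Martens, de Melo and van Strien; see \cite{MMS}. These proofs rest on the order of the line and on the distortion of real cross ratios.

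It is natural to ask whether the same holds on the curves and trees, usually not smooth, which holomorphic maps preserve in the plane. If $f$ restricts to a homeomorphism of a Jordan curve containing no critical point, a Riemann map reduces the question to Denjoy's theorem \cite{Gh}. \'Swi\c atek \cite{Sw} allowed critical points, under the assumption that the curve is a quasicircle. Petersen \cite{Pe} showed that the conjugacy to the rotation is then quasisymmetric exactly when the rotation number is of bounded type. To our knowledge, the question has remained open for homeomorphisms with critical points beyond quasicircles, and for non-invertible maps even on quasicircles. For Julia sets there are results which use global information, such as local connectivity for polynomials \cite{BL} or expansion along the critical orbits \cite{GS}.

Recently Ye \cite{Ye} proved Sullivan's no wandering domain theorem by comparing hyperbolic areas. Prochorov, Rempe and Waterman \cite{PRW}, and Drach, Pardo-Sim\'on and U\v cakar \cite{DPU}, adapted his method to exclude wandering domains with bounded orbit. Lim \cite{Li} applied it to the Lebesgue measure of invariant and wandering subsets of Julia sets. Our first aim is to make hyperbolic area control continua which themselves have no area. The only geometric information we need is the following.

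\begin{definition}\label{strand}
A compact set $X\subset \mathbb C$ is finitely stranded if for every $\epsilon>0$ there is an $N(\epsilon)<\infty$ such that no disk $B(z,r)$ meets more than $N(\epsilon)$ pairwise disjoint subcontinua of $X$ of diameter at least $\epsilon r$.
\end{definition}

\begin{remark}\label{examples}
The following sets are finitely stranded (see \S5.1):
\begin{itemize}
\item[1.] sets with $\mathcal H^{1}(X\cap B(z,r))\le Cr$ for all $z$ and $r$, such as Ahlfors regular curves;
\item[2.] quasi-trees, that is, dendrites whose arcs satisfy $\diam[a,b]\le C|a-b|$;
\item[3.] finite graphs whose edges are quasi-arcs, such as quasicircles;
\item[4.] boundaries of John domains.
\end{itemize}
\end{remark}

Our main theorem, proved in Section 2, answers the question for all of these sets.

\begin{A}
Let $X$ be finitely stranded and let $f$ be holomorphic in a neighborhood of $X$, with $f(X)\subset X$. Then every wandering continuum in $X$ converges to an attracting or parabolic cycle.
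\end{A}

Nothing is assumed about the critical points, and $f|X$ need not be injective. Some hypothesis on $X$ is necessary: the radial segments of an annulus wander under an irrational rotation.

\begin{corollary}\label{cor}
Let $f$ be holomorphic in a neighborhood of a finitely stranded Jordan curve $\gamma$.
\begin{itemize}
\item[1.] If $f:\gamma\to\gamma$ is a homeomorphism without periodic points, then it is topologically conjugate to an irrational rotation.
\item[2.] If $f:\gamma\to\gamma$ is a covering of degree $d\ge2$ and no cycle in $\gamma$ is attracting or parabolic, then it is topologically conjugate to $z\mapsto z^{d}$ on the unit circle.
\end{itemize}
\end{corollary}

Here is an outline of the proof. We use the hyperbolic metric of the set of points which stay near $X$ for $L$ steps. The failure of $f$ to expand this metric is recorded by a measure whose mass is bounded independently of $L$ (Lemma~\ref{loss}). This bound also disposes of continua which meet a region of normality (Lemma~\ref{stable}). These two lemmas are versions of the area arguments of \cite{Ye}, \cite{PRW} and \cite{DPU}; we include proofs of the forms we need. The new step is Proposition~\ref{count}. A continuum of definite hyperbolic size cannot lose half of its size without using a definite amount of the measure, and in a finitely stranded set each part of the measure is used a bounded number of times. So only boundedly many such continua with disjoint orbits can shrink. But for large $L$ a wandering continuum contains as many of them as we please. For real analytic interval maps this gives a proof of the classical theorem with no combinatorial analysis.

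For homeomorphisms of a Jordan curve, a condition at finitely many points is enough.

\begin{definition}\label{john}
Let $f$ be holomorphic near a Jordan curve $\gamma$ with $f(\gamma)=\gamma$, and let $\Omega$ be a component of $\widehat{\mathbb C}-\gamma$.
\begin{itemize}
\item[1.] A point $c\in\gamma$ is critical for $\Omega$ if there is no neighborhood $V$ of $c$ such that $f$ is injective on $V\cap\Omega$.
\item[2.] A John arc in $\Omega$ at $v\in\gamma$ is an arc $\beta\subset\Omega\cup\{v\}$ ending at $v$ such that $\diam\beta[v,z]\le C\dist(z,\gamma)$ for some $C$ and all $z\in\beta$.
\item[3.] The side $\Omega$ is admissible if there is a John arc in $\Omega$ at $f(c)$ for every $c$ which is critical for $\Omega$.
\end{itemize}
\end{definition}

For instance, $\Omega$ is admissible if each critical value is a vertex of an open triangle contained in $\Omega$. The next theorem is proved in Section 3.

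\begin{B}
Let $f$ be holomorphic in a neighborhood of a Jordan curve $\gamma$, and let $f:\gamma\to\gamma$ be a homeomorphism without periodic points. If one side of $\gamma$ is admissible, then $f|\gamma$ is topologically conjugate to an irrational rotation.
\end{B}

As in \cite{Gh}, we transfer $f$ to the circle by a Riemann map. The resulting homeomorphism has finitely many singular points, and its behavior to the left and to the right of such a point is a priori unrelated. The John arc forces the two sides to match (Lemma~\ref{qs}). After that the Herman--\'Swi\c atek real bounds can be established (Lemma~\ref{real}). Using these bounds on both sides, we obtain in Section 4

\begin{C}
Let $f$ be holomorphic in a neighborhood of a Jordan curve $\gamma$, and let $f:\gamma\to\gamma$ be a homeomorphism whose rotation number is irrational of bounded type. Then $\gamma$ is a quasicircle if and only if both of its sides are admissible.
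\end{C}

We do not settle Denjoy's problem for completely arbitrary Jordan curves. By Theorems A and B, a counterexample would have to be not finitely stranded, and on each side it would have a critical value which no John arc reaches.

Section 5 verifies Remark~\ref{examples} and states, as Theorems A.1--A.3, three known facts used in the text.

\section{Wandering Continua in Finitely Stranded Sets}

\subsection{The Trapped Sets and Their Hyperbolic Metrics}

\subsubsection{Notation}
Hyperbolic metrics have curvature $-1$, and on a disconnected open set they are taken component by component. For a compact set $A$, let $\widehat A$ be the union of $A$ and its bounded complementary components. Then $\diam\widehat A=\diam A$, and $f(\widehat A)\subset\widehat{f(A)}$ whenever $f$ is holomorphic near $\widehat A$. Recall that each point of a continuum can be joined to the whole continuum by a continuous increasing family of subcontinua.

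\subsubsection{The choice of neighborhoods}
Let $U\supset X$ be the interior of a finite union of closed squares of a grid, so fine that $f$ is holomorphic near $\overline U$. Let $D=\diam U$, and let $\mathcal C$ be the finite set of critical points in $\overline U$. Fix a compact neighborhood $Y\subset U$ of $X$, and choose $0<\delta<D$ such that
\begin{itemize}
\item[1.] every component of $\mathbb C-U$ has diameter greater than $\delta$,
\item[2.] the closed $2\delta$-neighborhood of $X$ lies in $Y$,
\item[3.] every subset of $Y$ of diameter at most $\delta$ lies in a domain on which either $f$ is injective, or $f=f(c)+\varphi^{k}$ with $c\in\mathcal C$ and $\varphi$ univalent.
\end{itemize}
For $L\ge0$ define
$$
O_{L}=\{z\:\big|\: f^{j}(z)\in U \hbox{ for } 0\le j\le L\},\qquad R_{L}(z)=\dist(z,\mathbb C-O_{L}).
$$
The sets $O_L$ are open, contain $X$, and satisfy
$$
O_{L+1}=U\cap f^{-1}(O_{L})\subset O_{L}.
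$$
Let $O_\infty=\bigcap_L O_L$. Then $R_L$ decreases to $R_\infty=\dist(\cdot,\mathbb C-O_\infty)$. We write $\rho_L$ and $d_L$ for the hyperbolic density and distance of $O_L$. \emph{All constants in this section are independent of $L$.}

\begin{lemma}\label{hull}
Let $A$ be a continuum.
\begin{itemize}
\item[1.] If $A\subset O_L$ and $\diam f^{j}(A)\le\delta$ for $0\le j\le L$, then $\widehat A\subset O_L$.
\item[2.] If $A\subset Y$, $\diam A\le\delta$ and $\widehat{f(A)}\cap f(\mathcal C)=\emptyset$, then $f$ is injective on $A$.
\end{itemize}
\end{lemma}

\begin{proof}
A component of $\mathbb C-U$ which meets $\widehat A$ lies in a bounded component of $\mathbb C-A$, so it has diameter at most $\delta$. Hence $\widehat A\subset U$. The same applies to each $f^j(A)$, and $f^{j}(\widehat A)\subset\widehat{f^{j}(A)}$ by induction. This proves (1).

For (2) we may suppose that $f=f(c)+\varphi^k$ on $A$. Since $f(c)\notin\widehat{f(A)}$, the function $\zeta-f(c)$ has a continuous $k$-th root $\sigma$ on $f(A)$. The quotient $\varphi/(\sigma\circ f)$ is continuous on $A$ and its values are roots of unity, so it is constant. As $\varphi$ is injective, so is $f|A$.
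\end{proof}

\begin{lemma}\label{density}
There is a $\kappa>0$ such that $\kappa/R_L\le\rho_L\le 2/R_L$ on $O_L$. Consequently
\begin{equation}\label{dist}
d_L(a,b)\ge\kappa\log\Big(1+\frac{|a-b|}{R_L(a)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound is the Schwarz lemma. Let $\phi$ be a universal covering map from the unit disk onto the component of $O_L$ containing $z$, with $\phi(0)=z$. For $j\le L$ we have $|f^j(\phi(\zeta))-f^j(z)|\le D|\zeta|$. Put $s=\delta/(2D)$ and $A=\phi(\overline{B(0,s)})$. By Lemma~\ref{hull}, $\widehat A\subset O_L$, so $A$ has a simply connected neighborhood in $O_L$. Therefore $\phi$ is injective on $B(0,s)$. Koebe's theorem gives $R_L(z)\ge s|\phi'(0)|/4$, that is, $\rho_L(z)\ge s/(2R_L(z))$. Finally (\ref{dist}) follows by integration, since $R_L(z)\le R_L(a)+|z-a|$.
\end{proof}

\subsection{The Loss Measure}

Define $w_L$ on $U-\mathcal C$ by
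$$
w_L(z)=\log^{+}\frac{\rho_L(z)}{\rho_L(f(z))\,|f'(z)|}\quad\hbox{for } z\in O_{L+1},
$$
and $w_L=0$ elsewhere. Thus $w_L$ is positive exactly where $f$ contracts the metric. Let $\nu_L$ be the measure
$$
d\nu_L=(1-e^{-2w_L})\,\rho_L^{2}\,dx\,dy
$$
on the set $\{w_L>0\}$.

\begin{lemma}\label{loss}
The function $w_L$ is subharmonic on $U-\mathcal C$, and there is a constant $C_0$ such that $\nu_L(Y)\le C_0$ for all $L$.
\end{lemma}

\begin{proof}
Let $z\in U-\mathcal C$, and let $B\subset U$ be a disk centered at $z$ on which $f$ is injective. Then $f$ maps $B\cap O_{L+1}$ conformally onto $f(B)\cap O_L$, and $B\cap O_{L+1}\subset O_L$. By Theorem A.1, for $\zeta\in B\cap O_{L+1}$,
\begin{equation}\label{coth}
w_L(\zeta)\le\log\coth\frac{d(\zeta)}2,\qquad d(\zeta)=d_L\big(f(\zeta),\,O_L-f(B)\big).
\end{equation}

Suppose that $z\in\partial O_{L+1}$. Then $f(z)\notin O_L$, so $O_L$ lies in a large disk punctured at $f(z)$. Hence $d(\zeta)\to\infty$ as $\zeta\to z$. This shows that $w_L$ is continuous on $U-\mathcal C$. On the open set $\{w_L>0\}$ the curvature equation gives
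\begin{equation}\label{lap}
\Delta w_L=\rho_L^2-(\rho_L\circ f)^2|f'|^2=(1-e^{-2w_L})\rho_L^2>0 .
\end{equation}
A continuous non-negative function which is subharmonic where it is positive is subharmonic. This proves the first assertion.

All the $O_L$ lie in one disk, so $d(z)$ is at least a constant times the Euclidean distance from $f(z)$ to $\mathbb C-f(B)$. Near a critical point $c$ of local degree $k$ we can take the radius of $B$ comparable to $|z-c|$, and this distance is then at least a constant times $|z-c|^{k}$. Let $m$ be the largest local degree and put
$$
v_L(z)=w_L(z)+m\sum_{c\in\mathcal C}\log|z-c| .
$$
By (\ref{coth}), $v_L$ is bounded above on compact subsets of $U$, uniformly in $L$. So it extends subharmonically to $U$. Since $w_L\ge0$, the functions $v_L$ are bounded in $L^1_{loc}(U)$. Take a smooth $\chi\ge0$ with compact support in $U$ and $\chi=1$ on $Y$. By (\ref{lap}), the positive measure $\Delta v_L$ dominates $\nu_L$. Thus
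$$
\nu_L(Y)\le\int v_L\,\Delta\chi\,dx\,dy\le C_0 . \qedhere
$$
\end{proof}

\subsection{The Stable Case}

\begin{lemma}\label{stable}
Let $x\in\inte O_\infty$ and $x_n=f^n(x)$. Suppose that $\dist(x_n,X)\to0$, and that $f^n(z)-x_n\to0$ for all $z$ near $x$. Then $x_n$ converges to a cycle.
\end{lemma}

\begin{proof}
Let $W_n$ be the component of $\inte O_\infty$ containing $x_n$. Then $f(W_n)\subset W_{n+1}$. By Vitali's theorem,
\begin{equation}\label{asym}
f^t(z)-x_{n+t}\to0\quad\hbox{as } t\to\infty,\hbox{ locally uniformly on } W_n.
\end{equation}

Suppose first that $W_i=W_{i+p}$ for some $i$ and some $p\ge1$. Then $x_{n+p}-x_n\to0$, so $f^p$ fixes every point of the limit set $\omega(x)\subset X$. If $\omega(x)$ were infinite, $f^p$ would be the identity on a disk about one of its points. This disk contains some $x_n$, which contradicts (\ref{asym}). So $\omega(x)$ is finite, and therefore it is a cycle.

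Now suppose that the $W_n$ are pairwise disjoint. We derive a contradiction. Let $r_n=R_\infty(x_n)$. The disks $B(x_n,r_n)\subset W_n$ are disjoint, so $r_n\to0$. Also $W_n\cap f(\mathcal C)=\emptyset$ for large $n$. Choose $p_n\notin\inte O_\infty$ with $|p_n-x_n|=r_n$.

Fix $0<s<1$, and let $A_0=\overline{B(x_n,sr_n)}$ and $A_t=f^t(A_0)$. The function $\log(D/|f^t-p_{n+t}|)$ is non-negative and harmonic on $B(x_n,r_n)$. By Harnack's inequality,
$$
|f^t-p_{n+t}|\le D\,(r_{n+t}/D)^{(1-s)/(1+s)}\quad\hbox{on }A_0 .
$$
We may thus take $n$ so large that, for all $t\ge0$, we have $\diam A_t\le\delta$, $A_t\subset Y$ and $W_{n+t}\cap f(\mathcal C)=\emptyset$. By Lemma~\ref{hull}(1), $\widehat{A_t}\subset O_\infty$. As $\widehat{A_t}-A_t$ is open, it follows that $\widehat{A_t}\subset W_{n+t}$. By Lemma~\ref{hull}(2), $f$ is injective on every $A_t$.

Let $a_t$ be the $\rho_L$-area of $A_t$. Changing variables, we get $a_t-a_{t+1}\le\nu_L(A_t)$. Moreover $a_t\to0$, by (\ref{asym}) and because $\rho_L$ is bounded near $X$. The sets $A_t$ are disjoint, so $a_0\le C_0$ by Lemma~\ref{loss}. Let $L\to\infty$. From Lemma~\ref{density} and $R_\infty(z)\le|z-p_n|$ we obtain
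$$
C_0\ge\kappa^2\int_{A_0}\frac{dx\,dy}{|z-p_n|^2}=\pi\kappa^2\log\frac1{1-s^2}.
$$
This is false for $s$ close to $1$.
\end{proof}

\subsection{Counting the Continua Which Shrink}

In this subsection we fix $L$ and write $R,\rho,w,\nu$ for $R_L,\rho_L,w_L,\nu_L$. For a continuum $A\subset X$, let $\|A\|$ be its diameter with respect to $d_L$. We call $x\in X$ \emph{regular} if
$$
R(x)\le\delta\quad\hbox{and}\quad\dist(x,\mathcal C)\ge R(x)/2 .
$$
By the local normal form of $f$, there is a constant $0<\lambda\le1/8$ such that, for regular $x$, the map $f$ is injective on
$$
B_x=B(x,\lambda R(x)).
$$
Put $B_x'=B(x,R(x)/4)$ and $m(x)=\sup_{B_x}w$.

\begin{lemma}\label{mean}
There are constants $C_1,C_2$ such that $m(x)\le C_1$ and $m(x)\le C_2\,\nu(B_x')$ for every regular $x$.
\end{lemma}

\begin{proof}
Take $p\notin O_L$ with $|p-x|=R(x)$. Then $p\in U-O_{L+1}$, so $f(p)\notin O_L$. Let $z\in B_x'\cap O_{L+1}$. For $c\in\mathcal C$ we have $|z-c|\ge R(x)/4$, and hence $|\zeta-c|\le9|z-c|$ whenever $|\zeta-x|\le R(x)$. On $\overline U$, the function $|f'|$ is comparable to a product of powers of the distances to the points of $\mathcal C$. So $|f'(\zeta)|\le C|f'(z)|$ for all such $\zeta$, and
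$$
R(f(z))\le|f(z)-f(p)|\le 2CR(x)|f'(z)| .
$$
Since $R(z)\ge 3R(x)/4$, Lemma~\ref{density} gives $w(z)\le C_1$. Thus $w\le C_1$ on all of $B_x'$.

It follows that $w\le C'(1-e^{-2w})$ on $B_x'$. Also $\rho\ge\kappa/(2R(x))$ there. For $z\in B_x$ the disk $B(z,\lambda R(x))$ lies in $B_x'$, where $w$ is subharmonic. Therefore
$$
w(z)\le\frac1{\pi\lambda^2R(x)^2}\int_{B_x'}w\le C_2\,\nu(B_x'). \qedhere
$$
\end{proof}

Fix $\eta>0$ such that
\begin{equation}\label{eta}
(1+e^{C_1})\,\eta<\kappa\log(1+\lambda).
\end{equation}
Let $A\subset X$ be a continuum with $\|A\|\le\eta$, and let $x\in A$, regular or not. By (\ref{dist}), $A\subset B(x,\lambda R(x))$. On this disk $\rho\le4/R(x)$. Hence
\begin{equation}\label{size}
\diam A\ge \|A\|\,R(x)/4 .
\end{equation}

\begin{lemma}\label{step}
Let $A\subset X$ be a continuum with $\|A\|\le\eta$ which contains a regular point $x$. Then $\|A\|\le e^{m(x)}\|f(A)\|$.
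\end{lemma}

\begin{proof}
Let $a,b\in A$. We show that $d_L(a,b)\le e^{m(x)}d_L(f(a),f(b))$. We may assume that $d_L(f(a),f(b))<\eta$. Let $\Gamma$ be a shortest geodesic in $O_L$ from $f(a)$ to $f(b)$. Starting at $a$, lift $\Gamma$ by $(f|B_x)^{-1}$ for as long as it remains in $f(B_x)$. The lift lies in $O_{L+1}$, and its length is at most $e^{m(x)}$ times that of $\Gamma$. So it stays within hyperbolic distance $(1+e^{C_1})\eta$ of $x$. By (\ref{dist}) and (\ref{eta}) it stays in a compact subset of $B_x$. Hence all of $\Gamma$ can be lifted. Since $f$ is injective on $B_x\supset A$, the lift ends at $b$.
\end{proof}

\begin{proposition}\label{count}
Let $X$ be finitely stranded. There is a constant $M$, independent of $L$, with the following property. If $A^1,\dots,A^n$ are subcontinua of $X$ with $\|A^i\|>\eta$, and the sets $f^t(A^i)$, $t\ge0$, $1\le i\le n$, are pairwise disjoint, then $n\le M$.
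\end{proposition}

\begin{proof}
By Definition~\ref{strand}, $\diam f^t(A^i)\to0$ as $t\to\infty$. As $\rho$ is bounded near $X$, also $\|f^t(A^i)\|\to0$. Take the last $t$ with $\|f^t(A^i)\|>\eta$, and choose a subcontinuum $E^i\subset f^t(A^i)$ with $\|E^i\|=\eta$. All the forward images of $E^i$ have hyperbolic diameter at most $\eta$. Let $\tau_i$ be the first time with $\|f^{\tau_i}(E^i)\|<\eta/2$. We call
$$
E^i_t=f^t(E^i),\qquad 0\le t<\tau_i,
$$
the members of the $i$-th \emph{run}, and we pick a point $x^i_t$ in each. The members of all the runs are pairwise disjoint, and by (\ref{size}),
\begin{equation}\label{big}
\diam E^i_t\ge\eta R(x^i_t)/8 .
\end{equation}

Let us first count the members for which $x=x^i_t$ is not regular. If $R(x)>\delta$, the member has diameter at least $\eta\delta/8$, and $X$ contains only boundedly many disjoint continua of this size. If $|x-c|<R(x)/2$ for some $c\in\mathcal C$, then $R(x)/2<R(c)<3R(x)/2$. So the member meets $B(c,R(c))$ and has diameter at least $\eta R(c)/12$. For each $c$ there are at most $N(\eta/12)$ such members. Thus there is a constant $M_1$ such that in all but $M_1$ runs every $x^i_t$ is regular.

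Consider only the runs of the latter kind. For each of them, Lemmas~\ref{step} and \ref{mean} give
\begin{equation}\label{pay}
\log2\le\log\frac{\|E^i\|}{\|f^{\tau_i}(E^i)\|}\le\sum_{t<\tau_i}m(x^i_t)\le C_2\sum_{t<\tau_i}\nu\big(B'_{x^i_t}\big).
\end{equation}
If $z\in B_x'$, then $3R(x)/4\le R(z)\le5R(x)/4$. By (\ref{big}), every member whose disk $B'_{x^i_t}$ contains $z$ meets $B(z,R(z))$ and has diameter at least $\eta R(z)/12$. So no point lies in more than $N(\eta/12)$ of these disks. All the disks lie in $Y$. Summing (\ref{pay}) over the runs and using Lemma~\ref{loss}, we get
$$
(n-M_1)\log2\le C_2\,N(\eta/12)\,C_0 . \qedhere
$$
\end{proof}

\subsection{Proof of Theorem A}

Let $K$ be a wandering continuum and $K_n=f^n(K)$. By Definition~\ref{strand}, $\diam K_n\to0$. Replacing $K$ by a forward image, we may assume that $\diam K_n\le\delta$ and $K_n\cap f(\mathcal C)=\emptyset$ for all $n\ge0$. There are three cases.

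In the first case, some $K_n$ separates the plane. Let $V$ be a bounded component of $\mathbb C-K_n$. By Lemma~\ref{hull}(1), $V\subset\inte O_\infty$, and $f^t(V)\subset\widehat{K_{n+t}}$. So Lemma~\ref{stable} applies to any point of $V$, and $K$ converges to a cycle.

In the second case, some $K_n$ contains a point $x\in\inte O_\infty$. Let $W$ be the component of $\inte O_\infty$ containing $x$. It contains a subcontinuum of $K_n$. The functions $f^t-f^t(x)$ are uniformly bounded on $W$ and tend to zero on this subcontinuum. By Vitali's theorem they tend to zero on $W$. Again Lemma~\ref{stable} shows that $K$ converges to a cycle.

In the remaining case, $\widehat{K_n}=K_n$ for all $n$, and $R_\infty=0$ on $K$. By Lemma~\ref{hull}(2), $f$ is injective on every $K_n$. Choose more than $M$ pairwise disjoint subcontinua $A^i$ of $K$, finitely many in all. Then the sets $f^t(A^i)$ are pairwise disjoint. Since $R_L\to0$ on $K$, it follows from (\ref{dist}) that $\|A^i\|>\eta$ for all $i$ when $L$ is large. This contradicts Proposition~\ref{count}, so this case does not occur.

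Thus $K$ converges to a cycle. Only countably many points land on the cycle, so by Theorem A.3 it is attracting or parabolic. This proves Theorem A. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
In (1), if Poincar\'e's semiconjugacy were not injective, a non-trivial fiber would be a wandering arc. Theorem A would then produce a cycle in $\gamma$.

In (2) there is a monotone semiconjugacy to $z^d$, and $f$ maps fibers homeomorphically onto fibers. By Theorem A, a non-trivial fiber cannot wander. So if there is one, some $f^p$ is an orientation-preserving homeomorphism of an arc onto itself. It is not the identity on this arc, for otherwise it would be the identity on $\gamma$ by analytic continuation. Hence some orbit converges to a cycle in $\gamma$ without landing on it. This contradicts Theorem A.3.
\end{proof}

\section{Denjoy's Theorem on a Jordan Curve}

\subsection{The Circle Map Induced by One Side}

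Let $f$ and $\gamma$ be as in Theorem B, and let $\Omega$ be an admissible side. Having no periodic points, $f|\gamma$ preserves orientation. Let $\psi$ be a conformal map from the unit disk onto $\Omega$, extended to a homeomorphism of the closures. Put $\Psi(\zeta)=\psi(e^{2\pi i\zeta})$ on the closure of the upper half plane $\mathbb H$. Let $g:\mathbb R\to\mathbb R$ be a homeomorphism with $\Psi\circ g=f\circ\Psi$, let $\theta$ be its rotation number, and let $h=g^{-1}$.

\begin{lemma}\label{branches}
For each $t\in\mathbb R$ there are an $r>0$ and univalent maps
$$
h_-:B(t,r)-[t,t+r)\to\mathbb C,\qquad h_+:B(t,r)-(t-r,t]\to\mathbb C,
$$
which agree with $h$ at the real points of their domains and preserve the sign of the imaginary part. Moreover, one of the following holds:
\begin{itemize}
\item[1.] $h_-$ and $h_+$ are restrictions of one univalent map on $B(t,r)$;
\item[2.] they map $B(t,r)\cap\mathbb H$ onto disjoint sets, and $\Psi(h(t))$ is critical for $\Omega$.
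\end{itemize}
\end{lemma}

\begin{proof}
Let $v=\Psi(t)$ and $c=\Psi(h(t))$. Near $c$ write $f=v+\varphi^k$ with $k\ge1$ and $\varphi$ univalent. For small $r$, the set $Q=\Psi(B(t,r)\cap\mathbb H)$ is a small Jordan domain with $v\in\partial Q$. There are $k$ branches of $f^{-1}$ on $Q$ with values near $c$, and each extends continuously to $\overline Q$. On the arc $\Psi((t-r,t))$ the map $(f|\gamma)^{-1}$ agrees with one of them, say $F_-$. On $\Psi((t,t+r))$ it agrees with one of them, say $F_+$.

Since $f(\gamma)=\gamma$, the sets $F_\pm(Q)$ do not meet $\gamma$. Near a non-critical point of $\gamma$, the map $f$ preserves the orientations of both the plane and $\gamma$, and hence the sides of $\gamma$. So $F_\pm(Q)\subset\Omega$. Put $h_\pm=\Psi^{-1}\circ F_\pm\circ\Psi$, using the branch of $\Psi^{-1}$ which sends $c$ to $h(t)$, and extend by reflection. If $F_-=F_+$ we can reflect across the whole diameter, which gives (1). Otherwise $F_-(Q)\cap F_+(Q)=\emptyset$, which gives (2).
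\end{proof}

Let $S$ be the set of $t$ for which (2) holds. It is finite modulo $1$.

\subsection{Quasisymmetry at the Critical Values}

We write $a\preceq b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\preceq b\preceq a$. We shall use that a connected subset of $\Omega$ of diameter $\preceq r$, at distance $\succeq r$ from $\gamma$, has bounded hyperbolic diameter in $\Omega$.

\begin{lemma}\label{two}
Let $\beta_-$ and $\beta_+$ be John arcs in $\Omega$ at $c$ which meet only at $c$. If $y_\pm\in\beta_\pm-\{c\}$ are close to $c$ and $|y_--c|\asymp|y_+-c|$, then the hyperbolic distance $d_\Omega(y_-,y_+)$ is bounded.
\end{lemma}

\begin{proof}
First let $y,y'$ lie on the same John arc $\beta$, with $y'\in\beta[c,y]$ and $|y-c|\asymp|y'-c|\asymp r$. The subarc between them has diameter $\preceq r$. Each of its points $z$ satisfies $\dist(z,\gamma)\succeq\diam\beta[c,z]\ge|y'-c|$. So $d_\Omega(y,y')$ is bounded.

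It now suffices to find, for each small $r$, points of $\beta_-$ and $\beta_+$ on the circle $|y-c|=r$ which are a bounded distance apart. Shorten $\beta_\pm$ if necessary and join their free ends in $\Omega$, so as to form a Jordan curve $\Gamma\subset\Omega\cup\{c\}$. Since $\gamma-\{c\}$ is connected, one component $\Sigma$ of $\widehat{\mathbb C}-\Gamma$ does not meet $\gamma$. For small $r$ the circle separates $c$ from the joining arc in $\overline\Sigma$. It therefore contains a connected set $\sigma\subset\overline\Sigma$ which meets both $\beta_-$ and $\beta_+$. A segment of length less than $r/2$ from $\sigma$ to $\gamma$ must meet $\beta_-\cup\beta_+$ at a point $z$ with $|z-c|\ge r/2$. Such a point has $\dist(z,\gamma)\succeq r$. Thus $\dist(\sigma,\gamma)\succeq r$, and $\sigma$ has bounded hyperbolic diameter.
\end{proof}

\begin{lemma}\label{qs}
The homeomorphism $h$ is quasisymmetric.
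\end{lemma}

\begin{proof}
Off $S$, $h$ is an analytic local diffeomorphism, and $h(x+1)=h(x)+1$. So it is enough to work near a point $t\in S$. We translate the coordinates so that $t=h(t)=0$, and keep the notation of the proof of Lemma~\ref{branches}.

Let $\beta$ be a John arc in $\Omega$ at $v$. The domain $Q$ contains all the points of $\Omega$ near $v$. So after shortening $\beta$ we have $B(z,|z-v|/C)\subset Q$ for all $z\in\beta-\{v\}$. The maps $F_\pm$ are $k$-th roots in a conformal coordinate, and their images avoid $\gamma$. Hence for $y=F_\pm(z)$,
$$
\diam F_\pm(\beta[v,z])\preceq|z-v|^{1/k}\asymp|y-c|\preceq\dist(y,\gamma).
$$
Thus $F_\pm(\beta)$ are John arcs at $c$ which meet only at $c$. By Lemma~\ref{two}, $d_\Omega(F_-(z),F_+(z))$ is bounded for $z\in\beta$ near $v$. For every small $s>0$ there is therefore a point $\zeta\in\mathbb H$, with $\Psi(\zeta)\in\beta$, such that
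\begin{equation}\label{close}
|\zeta|=s\quad\hbox{and}\quad d_{\mathbb H}(h_-(\zeta),h_+(\zeta))\le C .
\end{equation}

We claim that $\operatorname{Im}\zeta\succeq s$. Suppose, for instance, that $\xi=\operatorname{Re}\zeta<0$ and $\operatorname{Im}\zeta=\epsilon|\xi|$ with $\epsilon$ small. The map $h_-$ is univalent on $B(\xi,|\xi|)$. By Koebe's theorems, the image of the upper half of this disk contains the upper half disk of radius $|\xi|h'(\xi)/4$ about $h(\xi)$, and $|h_-(\zeta)-h(\xi)|\le2\epsilon|\xi|h'(\xi)$. By Lemma~\ref{branches}(2), $h_+(\zeta)$ lies outside that half disk. So the distance in (\ref{close}) is at least $\log(1/(8\epsilon))$. The case $\xi>0$ is symmetric, and the claim follows.

By the claim and Koebe's distortion theorem, $|h_\pm'|\asymp h'(\pm s)$ along the circular arc from $\pm s$ to $\zeta$. Also $h_\pm$ maps $B(\zeta,\operatorname{Im}\zeta)$ into $\mathbb H$. These facts give
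$$
|h_\pm(\zeta)-h(\pm s)|\preceq s\,h'(\pm s)\asymp\operatorname{Im}h_\pm(\zeta).
$$
By (\ref{close}), $|h_-(\zeta)-h_+(\zeta)|\preceq\operatorname{Im}h_-(\zeta)\asymp\operatorname{Im}h_+(\zeta)$. Hence
$$
h(s)+|h(-s)|\preceq s\,h'(s)\asymp s\,h'(-s).
$$
On the other hand, $h_\pm$ is univalent and omits $0$ on $B(\pm s,s)$, so $s\,h'(\pm s)\le4|h(\pm s)|$. We conclude that
\begin{equation}\label{power}
h'(x)\asymp h(|x|)/|x|\quad\hbox{and}\quad |h(x)|\asymp h(|x|)\quad\hbox{for small }x\ne0 .
\end{equation}
In particular $h(2s)\asymp h(s)$.

Consider two short adjacent intervals of length $l$, with common end point $x$ near $0$. If $l\le|x|/2$, then $h'\asymp h'(x)$ on both of them by (\ref{power}). If $l>|x|/2$, then each of them lies in $[-3l,3l]$ and contains an interval of length $l/4$ at distance at least $l/4$ from $0$. By (\ref{power}) both images then have length $\asymp h(l)$. The lemma follows.
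\end{proof}

\subsection{Real Bounds}

The estimates of this subsection go back to Herman and \'Swi\c atek (see \cite{Sw}). We follow the arrangement in \S4.3 of \cite{Zh}, which draws on \cite{dFdM}. Its advantage here is that it needs only coarse control at the boundedly many passages through a singular point.

Let $J$ be a closed interval in an open interval $T$, and let $T',T''$ be the components of $T-J$. Put
$$
\ell(J,T)=\log\Big(1+\frac{|J|}{|T'|}\Big)+\log\Big(1+\frac{|J|}{|T''|}\Big).
$$
This is twice the hyperbolic length of $J$ in $\mathbb C_T=\mathbb C-(\mathbb R-T)$.

\begin{lemma}\label{koebe}
For any $m$ and $\Lambda$ there is a $\Lambda'$ with the following property. If $\ell(J,T)\le\Lambda$ and the intervals $h^j(T)$, $0\le j\le n$, cover each point of $\mathbb R/\mathbb Z$ at most $m$ times, then $\ell(h^n(J),h^n(T))\le\Lambda'$.
\end{lemma}

\begin{proof}
By compactness there is an $r_0>0$ such that every disk $B(t,r_0)$ with $t\in\mathbb R$ lies in one of the disks of Lemma~\ref{branches}. Suppose that $T$ is short, $t\in T$ and $T\cap S=\emptyset$. Then $h|T$ extends to a holomorphic map from $\mathbb C_T\cap B(t,r_0)$ into $\mathbb C_{h(T)}$. The hyperbolic distance in $\mathbb C_T$ from $T$ to the outside of $B(t,r_0)$ is at least $\log(r_0/|T|)-C$. By the Schwarz lemma and Theorem A.1 there is an $r_1>0$ such that
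\begin{equation}\label{good}
\ell(h(J),h(T))\le(1+C|T|)\,\ell(J,T)\quad\hbox{if } |T|\le r_1 \hbox{ and } T\cap S=\emptyset .
\end{equation}
Now $\sum_j|h^j(T)|\le m$. So the product of the factors in (\ref{good}) along the chain is at most $e^{Cm}$. The number of steps to which (\ref{good}) does not apply is bounded in terms of $m$. At each of these steps, Lemma~\ref{qs} bounds the new value of $\ell$ in terms of the old one.
\end{proof}

Let $p_n/q_n$ be the convergents of $\theta$, and put $G_n=g^{q_n}-p_n$.

\begin{lemma}\label{real}
There is a constant $C$ such that for all $n\ge1$ and all $y\in\mathbb R$,
$$
\frac1C\le\frac{|G_n(y)-y|}{|y-G_n^{-1}(y)|}\le C .
$$
\end{lemma}

\begin{proof}
Write $G=G_n$, and let $I(y)$ be the closed interval between $y$ and $G(y)$. Call $y$ \emph{$\Lambda$-good} if $|I(y)|\le\Lambda|I(G(y))|$ and $|I(y)|\le\Lambda|I(G^{-1}(y))|$. Apply Lemma~\ref{koebe} to $J=I(y)$ and to the interior $T$ of the union of $J$ and these two neighbors. The multiplicity is bounded by Theorem A.2. We get a $\Lambda$, independent of $n$ and $y$, such that
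\begin{equation}\label{spread}
y\hbox{ is $1$-good}\ \Longrightarrow\ h^j(y)\hbox{ is $\Lambda$-good for }0\le j\le12q_{n+1}.
\end{equation}

Let $x_0$ minimize $|I(\cdot)|$. It is $1$-good. Given $y$, by Theorem A.2 there is a $0\le j<2q_{n+1}$ such that $y\in I(x)$, where $x$ is an integer translate of $h^{j+5q_n}(x_0)$. By (\ref{spread}) the points $G^k(x)$, $|k|\le5$, are $\Lambda$-good. So the intervals $I(G^k(x))$, $|k|\le5$, have lengths comparable to $l=|I(x)|$.

Let $Y_k=I(G^k(y))$. Then
$$
Y_k\subset I(G^k(x))\cup I(G^{k+1}(x))\quad\hbox{and}\quad I(G^k(x))\subset Y_{k-1}\cup Y_k .
$$
Hence there is a constant $C'$ with $|Y_k|\le C'l$ and $|Y_{k-1}|+|Y_k|\ge l/C'$ for $|k|\le3$. Let $k\in\{-1,0\}$ and suppose that $|Y_k|<l/(2C')$. Then $|Y_{k\pm1}|>l/(2C')$, so $G^k(y)$ is $1$-good. By (\ref{spread}), $G^{k-1}(y)$ is $\Lambda$-good, which gives $|Y_k|\ge|Y_{k-1}|/\Lambda\ge l/(2C'\Lambda)$. In every case, $|Y_{-1}|$ and $|Y_0|$ are both comparable to $l$.
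\end{proof}

\subsection{Proof of Theorem B}

Let $\pi:\mathbb R\to\mathbb R$ be the monotone semiconjugacy with $\pi\circ g=\pi+\theta$. Suppose that some fiber of $\pi$ is an interval $[a,b]$ with $a<b$. Let $n\to\infty$ through the indices with $q_n\theta-p_n>0$. Then $G_n(a)>b$. On the other hand, $G_n^{-1}(a)<a$ and $\pi(G_n^{-1}(a))\to\pi(a)$, so $G_n^{-1}(a)\to a$. This contradicts Lemma~\ref{real} with $y=a$. Hence $\pi$ is a homeomorphism, and Theorem B follows. \qed

\section{Invariant Curves with Bounded Type Rotation Numbers}

\subsection{The Conjugacy Seen from One Side}

Let $\Omega$ be an admissible side. With the notation of Section 3, put $H=\pi^{-1}$.

\begin{lemma}\label{conj}
If $\theta$ is of bounded type, then $H$ is quasisymmetric.
\end{lemma}

\begin{proof}
Let $\alpha_n=|q_n\theta-p_n|$. There is an integer $b$ with $\alpha_{n-1}\le b\,\alpha_n$ for all $n$. By Lemma~\ref{real}, $H$ maps any two adjacent intervals of length $\alpha_n$ to intervals of comparable length. Given a small $s>0$, take $n$ with $\alpha_n\le s<\alpha_{n-1}$. The interval $[t,t+s]$ contains $[t,t+\alpha_n]$ and lies in $[t,t+b\alpha_n]$, and similarly on the left of $t$. Therefore
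\begin{align*}
H(t+s)-H(t)&\asymp H(t+\alpha_n)-H(t)\\
&\asymp H(t)-H(t-\alpha_n)\asymp H(t)-H(t-s). \qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem C}

Suppose that $\gamma$ is the image of the unit circle under a quasiconformal homeomorphism of the plane. Such a map is quasisymmetric, so it sends short radial segments ending on the circle to John arcs. Thus both sides are admissible.

Conversely, suppose that both sides $\Omega_1$ and $\Omega_2$ are admissible. Let $\psi_j$, $\Psi_j$ and $H_j$ be the maps associated with $\Omega_j$. Each $\Psi_j\circ H_j$ is a homeomorphism from $\mathbb R/\mathbb Z$ onto $\gamma$ which conjugates an irrational rotation to $f$. So the two differ by an isometry of $\mathbb R/\mathbb Z$. By Lemma~\ref{conj}, the orientation-reversing circle homeomorphism $\psi_2^{-1}\circ\psi_1$ is quasisymmetric. Let $E$ be an orientation-reversing quasiconformal extension of it to the unit disk, and define
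$$
\Phi(z)=
\begin{cases}
\psi_1(z) & \text{for } |z|\le1,\\
\psi_2(E(1/\bar z)) & \text{for } |z|\ge1 .
\end{cases}
$$
Then $\Phi$ is a homeomorphism of the sphere which is quasiconformal off the unit circle. The circle is removable, so $\Phi$ is quasiconformal. Since $\gamma$ is the image of the unit circle, it is a quasicircle. This proves Theorem C. \qed

\section{Appendix}

\subsection{Examples of finitely stranded sets}

We verify Remark~\ref{examples}. Let $t=\epsilon r/8$, and cover $B(z,r)$ by a number of disks $B(a,t)$ which depends only on $\epsilon$. A continuum of diameter at least $8t$ which meets $B(a,t)$ contains a subcontinuum of the annulus $\{t\le|\zeta-a|\le3t\}$ meeting both boundary circles. So it suffices to bound the number $n$ of pairwise disjoint continua $K_1,\dots,K_n\subset X$ of this kind.

1. Each $K_i$ has length at least $2t$ and lies in $B(a,4t)$. So $n\le2C$.

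2. Choose $a_i,b_i\in K_i$ on the inner and the outer circle. The arcs $[a_i,b_i]\subset K_i$ are pairwise disjoint. If $n$ is large, there are $i\ne j$ with $|a_i-a_j|<t/C$ and $|b_i-b_j|<t/C$. The arcs $[a_i,a_j]$ and $[b_i,b_j]$ then have diameter less than $t$, so they are disjoint. But in a dendrite both of them contain the arc which joins $[a_i,b_i]$ to $[a_j,b_j]$.

3. Let the graph have $e$ edges. Each $K_i$ meets each edge in at most two components. So it contains a subarc of one edge of diameter at least $t/e$. Now apply the previous case to the edges.

4. Let $X=\partial\Omega$ with $\Omega$ a John domain. Choose $x_i\in K_i$ with $|x_i-a|=2t$. The John condition provides a constant $c>0$, a disk $\Delta_i\subset\Omega\cap B(x_i,t)$ of radius $ct$, and an arc in $(\Omega\cup\{x_i\})\cap B(x_i,t)$ from $x_i$ to $\Delta_i$. Suppose that three of these disks have a common point $p$. Each of the three continua is joined to $a$ and to $\infty$ by radial segments outside the open annulus, and to $p$ by an arc inside it. These connections avoid the other two continua. After thickening the continua slightly, we obtain a graph in the sphere which has $K_{3,3}$ as a minor. This is impossible. So no point lies in three of the disks, and comparing areas gives $n\le18/c^2$.

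\subsection{Quoted results}

\begin{Aone}
Let $O\subset\mathbb C$ be a hyperbolic open set, let $V$ be open, and let $z\in O\cap V$. If $d$ is the hyperbolic distance in $O$ from $z$ to $O-V$, then the hyperbolic densities satisfy $\rho_{O\cap V}(z)\le\coth(d/2)\,\rho_O(z)$.
\end{Aone}

Indeed, the universal covering map centered at $z$ sends $B(0,\tanh(d/2))$ into $O\cap V$, and the Schwarz lemma applies.

\begin{Atwo}[see Chapter I of \cite{MS}]
Let $g$ be a circle homeomorphism with irrational rotation number and convergents $p_n/q_n$. For $n\ge1$, let $I$ be the projection to the circle of the closed interval between $y$ and $g^{q_n}(y)-p_n$, where $g$ also denotes the lift. Then any $q_{n+1}$ consecutive iterates of $I$ have disjoint interiors, and any $2q_{n+1}$ consecutive iterates of $I$ cover the circle.
\end{Atwo}

\begin{Athree}
If an orbit of a holomorphic map converges to a cycle without landing on it, then the cycle is attracting or parabolic.
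\end{Athree}

Here attracting includes superattracting. The repelling and the linearizable indifferent cases are elementary. The non-linearizable irrational case is a theorem of P\'erez-Marco \cite{PM}.

\end{document}
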